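\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\mom}{\mathfrak{m}}

\begin{document}

\title{The Vlasov--Navier--Stokes limit of the Boltzmann equation for a mixture of light and heavy species}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Vlasov--Navier--Stokes system is a basic model for aerosols and thin sprays. Bernard, Desvillettes, Golse, and Ricci obtained it formally from the Boltzmann equation for a binary mixture, by letting the mass ratio tend to zero together with the Knudsen and Mach numbers. Here this limit is proved for hard spheres on the three-dimensional torus. Smooth solutions of the limit system, of any size, are approximated with an explicit rate on any compact interval of their lifespan. The heavy species need not be close to a Maxwellian. The proof starts from the probabilistic formulation of the collision operator, and from a change of variables for unequal masses that has been used to show compactness of the linearized operator. This turns the singular collision term of the heavy species into an exact difference quotient. Coercivity for the light species is obtained in a weight that is Gaussian only up to a large speed. Moreover, the limit is proved for unprepared data on a time interval independent of the small parameters, and the critical mass ratio is shown to give the Vlasov--Fokker--Planck--Navier--Stokes system.
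\end{abstract}

\section{Introduction\label{S1}}

The Vlasov--Navier--Stokes system describes a cloud of particles carried by a viscous incompressible gas, the two phases being coupled by a drag force. Much is known about its solutions, see, e.g., \cite{BDGM,HMM}, and \cite{GHMZ} for the version with velocity diffusion. Its derivation is far less complete. The drag term has been obtained by homogenization when the particles are prescribed \cite{DGR}, and the coupled system with diffusion has been obtained from particle models in which the drag law is postulated \cite{FLR}.

Bernard, Desvillettes, Golse, and Ricci \cite{BDGR} proposed to derive the fluid equation, the Vlasov equation, and the drag at once, from the Boltzmann equation for a mixture of light molecules and heavy particles. Their result is formal in the sense of \cite{BGL}: the existence, the uniform bounds, and the convergence of the kinetic solutions are assumed. For a single species the incompressible limit has been proved in several settings \cite{DEL,GSR,Guo}. For mixtures, the perturbative existence theory \cite{BD,WWW} and the fluid limits in \cite{BB,WWX} keep the masses fixed and all species close to Maxwellians. A vanishing mass ratio was studied by formal expansions in \cite{DL}, and rigorously, for space homogeneous solutions and without a fluid limit, in \cite{CD}; see also \cite{FG} for the Landau equation. To our knowledge, the limit proposed in \cite{BDGR} has remained unproved. We prove it for hard spheres, in the class of strong solutions.

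Let $\eps$ be the Knudsen number and $\eta$ the mass ratio. Two difficulties arise that are absent for fixed masses. First, a particle undergoes of order $1/\eta$ collisions per unit time, so its gain and loss terms cannot be estimated separately. Second, a particle of scaled velocity $v$ may give all its energy to one molecule. This multiplies the usual Gaussian weight of the molecule by $\exp(\eps^2|v|^2/4\eta)$, which is unbounded in the regime $\eta/\eps^2\to0$ of \cite{BDGR}.

For the first difficulty we use the idea behind Bernhoff's proof of compactness of the linearized collision operator for mixtures \cite{Be}, which builds on Kogan \cite{Kogan}; see also \cite{BGPS} for unequal masses. The conservation laws are written as Dirac measures, and the variables are changed so that the unknown is evaluated at the variable of integration. For unequal masses the remaining integral is over a sphere \cite[Section 4, part III]{Be}. We apply this to the nonlinear operator and follow the dependence on the mass ratio. The collision term of the particles becomes an average of difference quotients, and can be estimated like a Vlasov term.

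For the second difficulty we continue the Gaussian weight exponentially beyond the speed $\eps^{-1/2}$. The explicit kernel shows that this changes the compact part of the linearized operator by only $O(\eps^{1/2})$ in operator norm. Thus coercivity persists, and one energy estimate suffices. Non-Gaussian tails are more often treated by splitting the solution \cite{Caf,GMM}. The expansion of the gas distribution and the macro-micro energy method are classical \cite{BGL,DEL,Guo}, and acoustic waves are handled by the argument of Lions and Masmoudi \cite{LM}.

We do not treat global weak solutions, nor the other collision kernels and the inelastic model that are also considered formally in \cite{BDGR}.

The plan is as follows. Section \ref{S2} presents the model: the collision operators in Section \ref{S2.1}, the exchange of momentum and energy in Section \ref{S2.2}, and the linearized operator in Section \ref{S2.3}. The results are stated in Section \ref{S3}. Uniform bounds on the collision operators are obtained in Section \ref{S4}, and the two theorems are proved in Sections \ref{S5} and \ref{S6}.

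\section{Model\label{S2}}

In this section we introduce the scaled equations and collect the identities and known facts used later.

Consider two species of hard spheres, called particles and molecules, with distribution functions $F=F(t,x,v)$ and $f=f(t,x,w)$, where $x\in\T^3$ and $v,w\in\R^3$. The mass of a molecule is $\eta$ times that of a particle, and the number density of the particles is $\eta$ times that of the molecules. The velocity $w$ is measured in units of the thermal speed of the gas, and $v$ in units that are smaller by the factor $\eps$. In the scaling of \cite{BDGR} the Boltzmann equation for the mixture reads
\begin{equation}
\begin{aligned}
\partial_tF+v\cdot\nabla_xF&=\frac1\eta D(F,f)+\beta\eps\,Q(F,F),\\
\partial_tf+\frac1\eps w\cdot\nabla_xf&=\frac1{\eps^2}Q(f,f)+R(f,F).
\end{aligned}
\label{BE}
\end{equation}
Here $\beta$ is the ratio of the particle--particle and the particle--molecule cross sections. Collisions between particles are neglected in \cite{BDGR}, which amounts to $\beta=0$. We always assume that $\eps$ is small and that
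\begin{equation}
0<\eta\le\eps^2,\qquad 0\le\beta\le4.\label{par}
\end{equation}
We set $\delta:=\eta/\eps\le\eps$ and $\br v:=(1+|v|^2)^{1/2}$. The letters $c,C$ denote positive constants that are independent of $\eps,\eta,\beta$, unless otherwise stated.

\subsection{Collision operators\label{S2.1}}

Let $d\sigma$ be the uniform probability measure on $\mathbb{S}^2$. Collisions within one species are described by
\[
Q(f,g)(w)=\iint|w-w_*|\left(f(w')g(w_*')-f(w)g(w_*)\right)d\sigma\,dw_*,
\]
where $w',w_*'=(w+w_*\pm|w-w_*|\sigma)/2$. For a collision between the two species, let
\[
z=w-\eps v,\quad z'=|z|\sigma,\quad v'=v-\delta\,\frac{z'-z}{1+\eta},\quad w'=w+\frac{z'-z}{1+\eta}.
\]
Note that $z'=w'-\eps v'$ and $|z|\le\br w\br{\eps v}$. The corresponding operators are
\begin{align*}
D(F,f)(v)&=\iint|z|\left(F(v')f(w')-F(v)f(w)\right)d\sigma\,dw,\\
R(f,F)(w)&=\iint|z|\left(F(v')f(w')-F(v)f(w)\right)d\sigma\,dv.
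\end{align*}
With $\delta_0$ denoting the Dirac measure on $\R$, the transition probability is
\begin{equation}
|z|\,d\sigma=\frac1{2\pi}\,\delta_0\left(|z|^2-|z'|^2\right)dz'.\label{tp}
\end{equation}
In particular, the measure $|z|\,d\sigma\,dv\,dw$ is invariant under the interchange of $(v,w)$ and $(v',w')$.

The next lemma is the elastic case of the change of variables in \cite{Be}, applied to the nonlinear operators.

\begin{lemma}\label{L1}
Let $J=(1+\eta)^2/(1-\eta)^2$ and
\[
\tilde v=v+\delta\,\frac{|z|\sigma-z}{1-\eta},\qquad \tilde w=w+\frac{|z|\sigma-z}{1-\eta}.
\]
Then
\begin{align}
D(F,f)(v)&=\iint f(w)\,|z|\left(JF(\tilde v)-F(v)\right)d\sigma\,dw,\label{D}\\
R(f,F)(w)&=\iint F(v)\,|z|\left(Jf(\tilde w)-f(w)\right)d\sigma\,dv.\label{R}
\end{align}
\end{lemma}

\begin{proof}
Put $q=(1-\eta)/(1+\eta)$ and
\[
y=w'-\eps v=\frac{\eta z+z'}{1+\eta},\qquad y'=w-\eps v'=\frac{z+\eta z'}{1+\eta}.
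\]
Then $dy\,dy'=q^3dz\,dz'$, $|y|^2-|y'|^2=q(|z'|^2-|z|^2)$, and $y-y'=q(z'-z)$. Hence
\[
\delta_0\left(|z|^2-|z'|^2\right)dz\,dz'=J\,\delta_0\left(|y|^2-|y'|^2\right)dy\,dy',
\]
while $v'=v+\delta(y'-y)/(1-\eta)$ and $w'=w+(y-y')/(1-\eta)$. In the gain term of $D$, where $v$ is fixed, integrate in $y'$ by (\ref{tp}) and rename $(w',y)$ as $(w,z)$. In the gain term of $R$, where $w$ is fixed, integrate in $y$ and rename $(v',y')$ as $(v,z)$.
\end{proof}

The collision rules are invariant under the translations $(v,w)\mapsto(v+a,w+\eps a)$. We therefore let
\[
Z=(\nabla_x,\nabla_v)\text{ on functions of }(x,v),\qquad Z=(\nabla_x,\eps\nabla_w)\text{ on functions of }(x,w).
\]
Then the derivatives $Z^\alpha$, $\alpha\in\mathbb{N}^6$, obey the Leibniz rule for each of the bilinear operators $Q$, $D$, and $R$. Moreover, the commutator of $Z^\alpha$ with $v\cdot\nabla_x$, or with $\eps^{-1}w\cdot\nabla_x$, is a linear combination of derivatives $Z^{\alpha'}$ with $|\alpha'|=|\alpha|$, and its coefficients do not depend on $\eps$.

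\subsection{Collision invariants and exchange terms\label{S2.2}}

Let $M(w)=(2\pi)^{-3/2}e^{-|w|^2/2}$. The collision invariants of $Q$ are the linear combinations of $1$, $w_1,w_2,w_3$, and $|w|^2$. Denote
\[
\mom(h)=\int(1,w,|w|^2)\,h\,dw,\qquad [h]=\int|h|\,e^{|w|}dw.
\]
Then $\mom(Q(f,g)+Q(g,f))=0$. We let $\Pi h=M\varphi$, where $\varphi$ is the collision invariant such that $\mom(M\varphi)=\mom(h)$, and we put $h^\perp=h-\Pi h$.

The mean force on a particle is, up to the factor $(1+\eta)^{-1}$,
\[
a_f(v)=\frac1\eps\int f\,|z|z\,dw.
\]
The map $z\mapsto|z|z$ has a Lipschitz derivative. Hence, for $f=M+\eps h$,
\begin{equation}
a_f(v)=\int h\,|w|w\,dw-\kappa v+O\left(\eps(1+[h])\br v^2\right),\label{af}
\end{equation}
where
\[
\kappa=\frac43\int M|w|\,dw=\frac13\int M|w|^3dw=\frac83\sqrt{\frac2\pi}.
\]
Averaging $w'-w$ and $|w'|^2-|w|^2$ over $\sigma$, we obtain $\int R(f,F)\,dw=0$ and
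\begin{equation}
\begin{aligned}
\frac1\eps\int wR(f,F)\,dw&=-\frac1{1+\eta}\int Fa_f\,dv,\\
\frac1\eps\int|w|^2R(f,F)\,dw&=-\frac{2\eps}{1+\eta}\int F\,v\cdot a_f\,dv-\frac{2\delta}{(1+\eta)^2}\iint Ff|z|^3dv\,dw.
\end{aligned}
\label{ex}
\end{equation}

\subsection{Linearized collision operator\label{S2.3}}

Let $\cL h=Q(M,h)+Q(h,M)$ and $Lg=-M^{-1/2}\cL(M^{1/2}g)$. For a collision invariant $\varphi$, squaring the identity $\varphi'+\varphi_*'=\varphi+\varphi_*$ gives
\begin{equation}
Q(M\varphi,M\varphi)=-\tfrac12\cL(M\varphi^2).\label{sq}
\end{equation}
We quote the following classical result, see \cite{Grad} and \cite[Chapter 3]{Glassey}.

\begin{proposition}\label{P1}
The operator $L$ is self-adjoint on $L^2(dw)$, and $L=\nu-K$, where $c\br w\le\nu(w)\le C\br w$ and $K$ is compact. The integral kernel of $K$ is $k_2-k_1$, where, with $d=|w-w_*|$ and constants $c_1,c_2>0$,
\[
k_1=c_1d\,e^{-(|w|^2+|w_*|^2)/4},\qquad k_2=\frac{c_2}{d}\exp\left(-\frac{d^2}8-\frac{(|w|^2-|w_*|^2)^2}{8d^2}\right).
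\]
The null space of $L$ consists of the functions $M^{1/2}\varphi$, with $\varphi$ a collision invariant. If $P$ is the orthogonal projection onto it, then
\[
\int gLg\,dw\ge c\int\br w\,(g-Pg)^2dw\qquad\text{for }g\in L^2(\br w\,dw).
\]
\end{proposition}

Let $A=w\otimes w-|w|^2I/3$. By Proposition \ref{P1} there is a unique matrix $\hat A$, with entries in $L^2(\br wM^{-1}dw)$, such that $\cL\hat A=-MA$ and $\Pi\hat A=0$. Since $\cL$ commutes with orthogonal transformations, $\hat A$ is even in $w$ and
\begin{equation}
\int A\,(\hat A:X)\,dw=\int\hat A\,(A:X)\,dw=\mu\,(X+X^T)\label{mu}
\end{equation}
for every traceless matrix $X$. Here $\mu=\frac1{10}\int A:\hat A\,dw>0$ is the viscosity of the gas.

\section{Main Results\label{S3}}

We now state the convergence results: Theorem \ref{T1} for prepared data and Theorem \ref{T2} for general data.

For $0\le\tau\le1$ the limit system is
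\begin{equation}
\begin{aligned}
&\partial_tF^0+v\cdot\nabla_xF^0=\kappa\,\mathrm{div}_v\left((v-u)F^0+\tau\nabla_vF^0\right),\\
&\partial_tu+u\cdot\nabla_xu+\nabla_xp=\mu\Delta_xu+\kappa\int(v-u)F^0dv,\qquad\mathrm{div}_xu=0.
\end{aligned}
\label{VNS}
\end{equation}
It is the Vlasov--Navier--Stokes system if $\tau=0$, and the Vlasov--Fokker--Planck--Navier--Stokes system if $\tau>0$.

For $N\ge2$ define the weight
\[
m_N=\omega M^{-1/2}=(2\pi)^{3/4}e^{\psi(|w|)},\quad\omega(w)=e^{-(|w|-N)_+^2/4},\quad\psi(r)=\frac{r^2-(r-N)_+^2}4.
\]
Unless otherwise stated, $N=\eps^{-1/2}$ and $m=m_N$. For the particles we use the weight $W(v)=e^{\br v}$. For functions $h(w)$, $H(v)$ and a positive function $\chi$, let
\[
\|h\|_\chi^2=\int\chi\,h^2m^2dw,\qquad\|H\|_\chi^2=\int\chi\,H^2W^2dv.
\]
The subscript is omitted if $\chi=1$, and then $(\cdot,\cdot)$ denotes the inner product. It is replaced by $\pm$ if $\chi=\br\cdot^{\pm1}$. Fix an integer $s\ge4$. For functions that also depend on $x$, let
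\[
\tn h_\chi^2=\sum_{|\alpha|\le s}\int_{\T^3}\|Z^\alpha h\|_\chi^2\,dx,
\]
and likewise for $H$. A solution of (\ref{BE}) on $[0,T]$ will mean a solution in the sense of distributions for which $\tn F+\tn f$ is bounded on $[0,T]$.

\begin{definition}
A solution $(F^0,u,p)$ of (\ref{VNS}) on $[0,T]$ is regular if it is smooth and $e^{2\br v}\partial_{x,v}^\alpha F^0$ is bounded for $|\alpha|\le s+3$.
\end{definition}

For $\tau=0$, any smooth solution for which $F^0$ has compact support at $t=0$ is regular, since the support remains bounded along the characteristics.

\begin{theorem}\label{T1}
Let $0\le\tau\le1$ and $T>0$, and let $(F^0,u,p)$ be a regular solution of (\ref{VNS}) on $[0,T]$. Then there are constants $c_0,C_0>0$ with the following property. Assume (\ref{par}), and let $F_{\rm in},f_{\rm in}\ge0$ be such that
\[
\Delta:=\eps+\left|\frac\eta{\eps^2}-\tau\right|+\tn{F_{\rm in}-F^0(0)}+\tn{\eps^{-1}(f_{\rm in}-M)-Mu(0)\cdot w}\le c_0.
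\]
Then (\ref{BE}) has a unique solution $(F,f)$ on $[0,T]$ with these initial data. It is nonnegative, and
\[
\sup_{0\le t\le T}\left(\tn{F-F^0}+\tn{\eps^{-1}(f-M)-Mu\cdot w}\right)\le C_0\Delta.
\]
\end{theorem}

Theorem \ref{T1} is proved in Section \ref{S5}. In the regime of \cite{BDGR} it takes the following form.

\begin{corollary}
Let $(F^0,u,p)$ be a regular solution of the Vlasov--Navier--Stokes system on $[0,T]$ with $F^0(0)\ge0$. Take $F_{\rm in}=F^0(0)$ and $f_{\rm in}=M(w-\eps u(0,x))$. If $\eps$ and $\eta/\eps^2$ are small enough, then the solution of (\ref{BE}) exists on $[0,T]$, and on this interval
\[
\|F-F^0\|_{H^s(\T^3\times\R^3)}+\left\|\frac1\eps\int wf\,dw-u\right\|_{H^s(\T^3)}\le C\left(\eps+\frac\eta{\eps^2}\right).
\]
\end{corollary}

\begin{proof}
Since $m\le M^{-1/2}$, Taylor's formula gives $\Delta\le C\eps+\eta/\eps^2$. The left-hand side is bounded by the norms in Theorem \ref{T1}, because $W\ge1$ and $m\ge ce^{|w|}$.
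\end{proof}

In the next result no solution of the limit system is given in advance, and the data may generate initial layers and acoustic waves. We denote by $\mathbb P$ the orthogonal projection of $L^2(\T^3)^3$ onto the divergence-free fields.

\begin{theorem}\label{T2}
For every $\Lambda\ge1$ there are $T,\eps_0,C_0>0$ with the following property. Assume (\ref{par}) and $\eps\le\eps_0$. Let $F_{\rm in}\ge0$ and $f_{\rm in}=M+\eps h_{\rm in}\ge0$ satisfy $\tn{F_{\rm in}}+\tn{h_{\rm in}}\le\Lambda$. Then (\ref{BE}) has a unique solution $(F,M+\eps h)$ on $[0,T]$. It is nonnegative, and $\tn F+\tn h\le C_0$.

Let $(F_n,M+\eps_nh_n)$ be a sequence of such solutions, with $\eps_n\to0$ and $\eta_n/\eps_n^2\to\tau$, and let $u_n=\int wh_n\,dw$. Then, along a subsequence,
\[
F_n\to F^0\ \text{ and }\ \mathbb Pu_n\to u\ \text{ in }C([0,T];L^2),\qquad u_n\rightharpoonup u\ \text{ weakly-$*$ in }L^\infty(0,T;H^s),
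\]
and $(F^0,u)$ solves (\ref{VNS}) in the sense of distributions, for some pressure $p$.
\end{theorem}

Theorem \ref{T2} is proved in Section \ref{S6}.

\section{Bounds on the collision operators\label{S4}}

Here we estimate $Q$, $\cL$, $R$, and $D$ uniformly in the parameters.

The function $\psi$ is increasing and convex, with $\psi(0)=0$ and $\psi'\le N/2$, while $t\mapsto\psi(\sqrt t)$ is concave. Moreover, $\psi(r)\ge r-1$, and $\psi(r)\ge2r-4$ if $N\ge4$. Consequently,
\begin{equation}
[h]+\|\Pi h\|_+\le C\|h\|,\qquad\int_{|w|>N}|h|\br w^2dw\le Ce^{-N/2}\|h\|_-\le C\eps^3\|h\|_-.\label{tail}
\end{equation}
We will also use that, for $a,b\in\R$, $\Phi\ge0$, and $\rho=\big|az/|z|+b\sigma\big|$,
\begin{equation}
\iint\mathbf 1_{\rho\ge\rho_0}\,\Phi(az+b|z|\sigma)\,d\sigma\,dz\le\rho_0^{-3}\int\Phi(z)\,dz.\label{iso}
\end{equation}
Indeed, once the angle between $z$ and $\sigma$ is given, $\rho$ is fixed, and the argument of $\Phi$ has length $\rho|z|$ and a uniformly distributed direction.

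\begin{lemma}\label{LQ}
For the weights $m_N$, uniformly in $N\ge2$, and also for the weight $W$,
\[
\|Q(h_1,h_2)\|_-\le C\left(\|h_1\|\,\|h_2\|_++\|h_1\|_+\|h_2\|\right).
\]
\end{lemma}

\begin{proof}
Since $W$ is comparable to $m_2$, it suffices to consider $m=m_N$. The bound for the loss term follows from $\int|w-w_*||h_2(w_*)|\,dw_*\le C\br w\|h_2\|$. With $G_i=m|h_i|$, the inner product of the gain term with $h_3$ is at most
\[
\iiint|w-w_*|\,G_1(w)G_2(w_*)G_3(w')\,\Theta\,d\sigma\,dw\,dw_*,\qquad\Theta=\frac{m(w')}{m(w)m(w_*)}.
\]
By symmetry we may restrict the integral to $|w_*|\le|w|$. If $|w_*'|\ge|w_*|$, then $|w'|\le|w|$, and $\Theta\le1/m(w_*)$. Otherwise $|w|^2$ and $|w_*|^2$ lie between $|w_*'|^2$ and $|w'|^2$ and have the same sum. Concavity then gives $\Theta\le1/m(w_*')$.

Let $\Omega=\{|w_*|\le|w|/4,\ |w'|\ge|w|/2\}$, and note that $|w_*'|\le\sqrt2|w|$. If $|w_*|>|w|/4$, then $|w_*'|\le6|w_*|$. If $|w'|<|w|/2$, then $\Theta\le Ce^{-\psi(|w|)/2}$, by convexity. In all cases
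\[
\Theta\le Ce^{-|w_*'|/6}+C\,\mathbf 1_\Omega\,e^{-|w_*|}.
\]
By the Cauchy--Schwarz inequality and the interchange of pre- and post-collisional velocities, the first term contributes at most
\[
C\left(\iint|w-w_*|G_1(w)^2G_2(w_*)^2\right)^{1/2}\left(\iint|w-w_*|G_3(w)^2e^{-|w_*|/3}\right)^{1/2},
\]
which has the required bound. On $\Omega$ we have $|w-w_*|\le C\br w^{1/2}\br{w'}^{1/2}$ and $|w'-w_*|\ge|w-w_*|/5$. For fixed $w_*$, apply the Cauchy--Schwarz inequality and (\ref{iso}), with $z=w-w_*$ and $a=b=1/2$. This bounds the second contribution by
\[
C\|h_1\|_+\|h_3\|_+\int G_2(w_*)e^{-|w_*|}dw_*\le C\|h_1\|_+\|h_2\|\,\|h_3\|_+.
\]
The lemma follows by duality.
\end{proof}

\begin{lemma}\label{LL}
For small $\eps$,
\begin{align}
|(S,\Pi h)|&\le C\left(|\mom(S)|+\eps^3\|S\|_-\right)\|h\|,\label{orth}\\
-(\cL h,h)&\ge c\|h^\perp\|_+^2-C\eps^6\|h\|^2.\label{coer}
\end{align}
Moreover, all derivatives of $\hat A$ belong to $L^2(\br wM^{-1}dw)$.
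\end{lemma}

\begin{proof}
If $\Pi h=M\varphi$, then $(S,\Pi h)=\int S\varphi\,dw+\int S\varphi(\omega^2-1)\,dw$. So (\ref{orth}) follows from (\ref{tail}).

We next show that the operator $\omega K\omega^{-1}-K$ has norm at most $C/N$ on $L^2(dw)$. Its kernel is $(k_2-k_1)(\omega(w)/\omega(w_*)-1)$, which vanishes unless $\ell:=\max(|w|,|w_*|)>N$. The part containing $k_1$ is bounded by $Cd\,e^{-|w|-|w_*|}\mathbf 1_{\ell>N}$, and so has Hilbert--Schmidt norm at most $Ce^{-N/2}$.

For the part containing $k_2$, let $\vartheta=N/\ell<1$ and $y=\big||w|^2-|w_*|^2\big|/d$. Since $(r-N)_+\le(1-\vartheta)r$ for $r\le\ell$, we have $|\log(\omega(w)/\omega(w_*))|\le(1-\vartheta)yd/4$. This part is therefore bounded by
\[
\frac Cd\exp\left(-\frac{(d-y)^2}8-\frac{\vartheta yd}4\right)\le\frac Cd\exp\left(-\frac{(d-y)^2}{16}-\frac{\vartheta d^2}{16}\right),
\]
which is symmetric in $w$ and $w_*$. Fix $w$, and write $w_*=w+rn$, with $r=d$ and $n\in\mathbb S^2$. Then $y=|r+2w\cdot n|$, so the integral of $e^{-(r-y)^2/16}$ over $n$ is at most $C/\br w$. Also, $\vartheta\ge N/(|w|+r)$. Hence the integral over $w_*$ is at most
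\[
\frac C{\br w}\int_0^\infty r\exp\left(-\frac{Nr^2}{16(|w|+r)}\right)dr\le\frac C{\br w}\left(\frac{|w|}N+\frac1{N^2}\right)\le\frac CN.
\]
Schur's test gives the claimed bound.

Suppose that $\Pi h=0$, and let $G=mh$. For a collision invariant $\varphi$ we have $\int GM^{1/2}\varphi\,dw=\int h(\omega-1)\varphi\,dw$. Thus $\|PG\|_{L^2}\le C\eps^3\|h\|$, and, by Proposition \ref{P1},
\begin{equation}
-(\cL h,h)=\int GLG\,dw-\int G\,(\omega K\omega^{-1}-K)G\,dw\ge c\|h\|_+^2\label{coer0}
\end{equation}
for small $\eps$. For general $h$, write $(\cL h,h)=(\cL h^\perp,h^\perp)+(\cL h^\perp,\Pi h)$. The last term is at most $C\eps^3\|h^\perp\|_+\|h\|$ in modulus, by (\ref{orth}) and Lemma \ref{LQ}. This proves (\ref{coer}).

Finally, suppose that the derivatives of $\hat A$ of order at most $j$ are bounded in $\|\cdot\|_+$, uniformly in $\eps$. This is true for $j=0$. Let $h$ be such a derivative of order $j$. Differentiating $\cL\hat A=-MA$ and using Lemma \ref{LQ}, we get $\|\nabla_w\cL h\|_-\le C$. For $0<|a|\le1/N$, the translation $h\mapsto h_a=h(\cdot+a)$ is uniformly bounded in the norms $\|\cdot\|_\pm$. The difference quotient $\partial_ah=(h_a-h)/|a|$ satisfies
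\[
\cL\partial_ah=\partial_a\cL h-Q(\partial_aM,h_a)-Q(h_a,\partial_aM).
\]
Therefore $\|(\partial_ah)^\perp\|_+\le C\|\cL\partial_ah\|_-\le C$, by (\ref{coer0}). The moments $\mom(\partial_ah)$ are bounded too. Letting $a\to0$ completes the induction, and the last assertion follows by monotone convergence as $\eps\to0$.
\end{proof}

\begin{lemma}\label{LR}
For small $\eps$,
\[
\|R(h,H)\|_-\le C\|h\|_+\|H\|\qquad\text{and}\qquad\|R(M,H)\|\le C\eps\|H\|.
\]
\end{lemma}

\begin{proof}
We use (\ref{R}). The loss term clearly satisfies the first bound. Since $\tilde w-\eps v=(|z|\sigma-\eta z)/(1-\eta)$, we have $|z|\le|\tilde w-\eps v|$, and so $|w|\le|\tilde w|+2\eps|v|$. It follows that
\[
|z|\le\br v\br w^{1/2}\br{\tilde w}^{1/2},\qquad m(w)\le e^{\sqrt\eps|v|}m(\tilde w).
\]
By Minkowski's inequality in $v$, and (\ref{iso}) with $\rho_0=1$, the gain term is bounded in $\|\cdot\|_-$ by $C\|h\|_+\int|H|\br ve^{\sqrt\eps|v|}dv\le C\|h\|_+\|H\|$.

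For the second bound, write $\tilde w=\eps v+|z|\sigma+\eta(|z|\sigma-z)/(1-\eta)$. This shows that $b:=\big||\tilde w|-|w|\big|\le3\eps(|v|+|w|)$. For $r$ between $|w|$ and $|\tilde w|$,
\[
m(w)(1+r)e^{-r^2/2}\le Ce^{Nb/2}(1+r)e^{-r^2/4}\le Ce^{Nb-|w|}.
\]
Here $Nb\le(|v|+|w|)/4$ for small $\eps$. As $J-1\le C\eta$, the mean value theorem gives
\[
m(w)\,|z|\,|JM(\tilde w)-M(w)|\le C\eps\,e^{(|v|-|w|)/2},
\]
and the second bound follows.
\end{proof}

For the particles we need the two weights
\[
\zeta(v)=\br{\eps v}\min\left(\br v,1/\eta\right),\qquad\lambda(v)=1+\eps\zeta(v).
\]
Note that $\br v\le\zeta\le\br v^2$. The next lemma shows that friction gains the weight $\zeta$, while a fluctuation of the gas costs only the weight $\lambda$.

\begin{lemma}\label{LD}
For small $\eps$ we have $\|D(H,h)\|_-\le C\|h\|\,\|H\|_+$ and
\begin{equation}
\frac\eps\eta\,\|D(H,h)\|_{1/\lambda}\le C\|h\|\left(\|H\|_\lambda+\|\nabla_vH\|_\lambda\right).\label{D1}
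\end{equation}
If $f=M+\eps h\ge0$, with $[h]\le\Lambda$, and $\eps$ is small depending on $\Lambda$, then
\begin{equation}
\frac1\eta\,(D(H,f),H)\le C_\Lambda\|H\|^2-c\|H\|_\zeta^2.\label{D2}
\end{equation}
\end{lemma}

\begin{proof}
\textbf{I. The bilinear bounds.} Fix $w$ and $\sigma$, and let $v_\theta=v+\theta(\tilde v-v)$, $0\le\theta\le1$. The map $v\mapsto v_\theta-v$ has Lipschitz constant at most $3\eta$, so $v\mapsto v_\theta$ is uniformly bi-Lipschitz. With $b=\theta\delta/(1-\eta)$,
\[
|v_\theta|=\big|(1+\eps b)v-bw+b|z|\sigma\big|\ge|v|-2b|w|.
\]
Hence, for $\chi=\lambda$ or $\chi=\br\cdot$, and any function $G$ of $v$,
\begin{equation}
\|G(v_\theta)\|_\chi\le Ce^{|w|/2}\|G\|_\chi.\label{shift}
\end{equation}
The first bound of the lemma follows from (\ref{D}), (\ref{shift}), and Minkowski's inequality.

For (\ref{D1}), note that $\delta^{-1}(J-1)|z|\le C\eps\br w\br{\eps v}\le C\br w\lambda$. If $\br v\le1/\eta$, then $\br{\eps v}^2\le\lambda$, and
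\[
\frac{|z|}\delta|H(\tilde v)-H(v)|\le C\br w^2\lambda(v)\int_0^1|\nabla H(v_\theta)|\,d\theta.
\]
If $\br v>1/\eta$, then $\br{\eps v}/\delta=\eps\zeta$, and the left-hand side is at most $\br w\lambda(v)(|H(\tilde v)|+|H(v)|)$. We conclude again by (\ref{D}) and (\ref{shift}).

\textbf{II. The dissipative bound.} Since $f\ge0$ and $2H(v)H(\tilde v)\le H(v)^2+H(\tilde v)^2$, formula (\ref{D}) gives
\[
2H\,D(H,f)\le D(H^2,f)+(J-1)H^2\int f|z|\,dw.
\]
We may assume that $\eps\Lambda\le1$, so that $[f]\le C$. Multiply by $W^2/\eta$, integrate, and interchange pre- and post-collisional velocities in the first term. With $X=\br{v'}-\br v$, we obtain
\[
\frac2\eta(D(H,f),H)\le\int\left(\Xi+C\br{\eps v}\right)H^2W^2dv,\qquad\Xi=\frac1\eta\iint f|z|\left(e^{2X}-1\right)d\sigma\,dw.
\]
It remains to prove that
\begin{equation}
\Xi+C\br{\eps v}\le C_\Lambda-c\zeta.\label{Xi}
\end{equation}
The collision rule gives $|v'-v|\le2\delta|z|$ and $|v'|\le|v|+2\delta|w|$. Therefore
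\begin{equation}
X\le2\delta|w|,\qquad|X|\le2\delta|z|,\qquad X\le\frac{\delta\,v\cdot(z-|z|\sigma)}{(1+\eta)\br v}+\frac{2\delta^2|z|^2}{\br v}.\label{X}
\end{equation}
In particular, $e^{2X}-1\le2X+2X^2e^{4\delta|w|}$, and so
\[
\Xi\le\frac{2\,v\cdot a_f(v)}{(1+\eta)\br v}+C\frac\eta{\eps^2}\br{\eps v}^3.
\]
We have $a_M(v)=-\eps^{-1}\nabla\Phi(\eps v)$, where $\Phi(y)=\frac13\int M|w-y|^3dw$. Here $\nabla\Phi(0)=0$, and the Hessian of $\Phi$ is bounded below by $\int M|w-y|\,dw\ge c\br y$. Thus $v\cdot a_M\le-c|v|^2\br{\eps v}$. Since also $|a_f-a_M|\le C\Lambda\br{\eps v}^2$,
\[
\Xi\le\br{\eps v}\left(C_\Lambda-c\br v+C\Lambda\eps\br v+C\eta|v|^2\right).
\]
This proves (\ref{Xi}) for $\br v\le c_*/\eta$, if $c_*>0$ is a small absolute constant and $\eps\Lambda$ is small.

Now let $\br v>c_*/\eta$, so that $\eps\br v>c_*/\eps$ is large. If $|w|\le1$ and $\sigma\cdot v\ge0$, then $|z|\ge\br{\eps v}/2$, and the last bound in (\ref{X}) gives $X\le-\eta\br v/2\le-c_*/2$. For all other $(w,\sigma)$ we use $X\le2\delta|w|$. Since $\int_{|w|\le1}f\,dw\ge c$, we find that $\eta\,\Xi\le(C\delta-c)\br{\eps v}$. As $\zeta\le\br{\eps v}/\eta$, this proves (\ref{Xi}) for small $\eps$.
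\end{proof}

\section{Stability\label{S5}}

In this section we prove Theorem \ref{T1}. It follows from a stability estimate that allows large remainders, and so will also serve for Theorem \ref{T2}.

Let $(F^0,u,p)$ be a regular solution of (\ref{VNS}) on $[0,T]$. From now on, constants may depend on this solution. Define $f^0=M+\eps g$, where $g=g_1+\eps g_2$ and
\[
g_1=Mu\cdot w,\qquad g_2=M\left(\tfrac12A:u\otimes u+p+\tfrac13|u|^2\right)-\hat A:\nabla_xu.
\]
By Lemma \ref{LL}, the functions $g_1$, $g_2$, and their derivatives in $(t,x)$ are bounded in $\tn\cdot_+$. Write
\[
F=F^0+H,\qquad f=f^0+\eps h,
\]
and let
\[
\cE=\tn H^2+\tn h^2,\quad\cD=\sum_{|\alpha|\le s}\int_{\T^3}\|(Z^\alpha h)^\perp\|_+^2dx,\quad\Delta_0=\eps+\left|\frac\eta{\eps^2}-\tau\right|.
\]

\begin{proposition}\label{P2}
For every $\Lambda\ge1$ there are $\eps_\Lambda,C_\Lambda>0$ such that the following holds for $\eps\le\eps_\Lambda$. If the initial data are nonnegative, $T'\le T$, and $e^{C_\Lambda T'}(\cE(0)+\Delta_0^2)<\Lambda^2$, then (\ref{BE}) has a unique solution on $[0,T']$. It is nonnegative, and
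\begin{equation}
\cE(t)+\frac c{\eps^2}\int_0^t\cD\,dt'\le e^{C_\Lambda t}\left(\cE(0)+\Delta_0^2\right),\qquad0\le t\le T'.\label{stab}
\end{equation}
\end{proposition}

Theorem \ref{T1} follows by taking $\Lambda=1$ and $T'=T$, since $\cE(0)+\Delta_0^2\le C\Delta^2$ and $\tn{\eps g_2}\le C\eps$.

\medskip
\begin{proof}[Proof of Proposition \ref{P2}]
The system (\ref{BE}) is equivalent to
\begin{align}
\partial_tH+v\cdot\nabla_xH&=\frac1\eta D(H,f)+\frac\eps\eta D(F^0,h)+\beta\eps Q(F,F)+S_1,\label{eH}\\
\partial_th+\frac1\eps w\cdot\nabla_xh&=\frac1{\eps^2}\cL h+\frac1\eps\left(Q(g,h)+Q(h,g)+Q(h,h)\right)\notag\\
&\quad+R(h,F)+\frac1\eps R(f^0,H)+S_2,\label{eh}
\end{align}
where
\begin{align*}
S_1&=\eta^{-1}D(F^0,f^0)-\kappa\,\mathrm{div}_v\left((v-u)F^0+\tau\nabla_vF^0\right),\\
S_2&=\eps^{-2}\cL g+\eps^{-1}\left(Q(g,g)-w\cdot\nabla_xg+R(f^0,F^0)\right)-\partial_tg.
\end{align*}
Bilinear terms are differentiated by the Leibniz rule. In every product below, the two factors carry at most $s$ derivatives each, and at most $s+1$ together. Since $s\ge4$, one of them carries at most $s-2$, and it is estimated in $L^\infty(\T^3)$ by Sobolev embedding. Note also that $\|Z^\alpha M\|_+\le C\eps$ for $\alpha\ne0$. For instance, Lemma \ref{LR} gives in this way
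\begin{equation}
\tn{\eps^{-1}R(f^0,G)}_-\le C\tn G.\label{Rf0}
\end{equation}

\textbf{I. The source terms.} We claim that
\begin{equation}
\tn{S_1}_{1/\lambda}\le C\Delta_0,\qquad\tn{S_2}_-\le C,\qquad\sum_{|\alpha|\le s}\|\mom(Z^\alpha S_2)\|_{L^2(\T^3)}\le C\eps.\label{src}
\end{equation}

By (\ref{D1}), the part $\eps^2g_2$ of $f^0$ contributes $O(\eps)$ to $\tn{S_1}_{1/\lambda}$. For the part $M+\eps g_1$ we use (\ref{D}), with $z$ as the variable of integration. Taylor's formula gives
\begin{align*}
(M+\eps g_1)(z+\eps v)&=M(z)\left(1+\eps(u-v)\cdot z\right)+O\left(\eps^2\br v^2e^{\eps|v|-|z|}\right),\\
\frac1\eta\int\left(JF^0(\tilde v)-F^0(v)\right)d\sigma&=4F^0-\frac{z\cdot\nabla_vF^0}\eps+\frac\eta{2\eps^2}\left(z\otimes z+\frac{|z|^2}3I\right):\nabla_v^2F^0\\
&\quad+O\left(\eps\br z^3e^{6\eps|z|-2\br v}\right).
\end{align*}
In the second expansion we used that $\eta/\eps\le\eps$ and $\delta^3/\eta\le\eps$. The remainders satisfy the same bounds after up to $s$ derivatives in $(x,v)$, taken at fixed $z$. Multiplying the two expansions and integrating against $|z|\,dz$, we obtain
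\[
\frac1\eta D(F^0,M+\eps g_1)=\kappa\left(3F^0+(v-u)\cdot\nabla_vF^0+\frac\eta{\eps^2}\Delta_vF^0\right)+O\left(\eps e^{-3\br v/2}\right),
\]
again with $s$ derivatives. This proves the first bound in (\ref{src}).

We have $\cL g_1=0$. By (\ref{sq}) and $\mathrm{div}_xu=0$, also $\cL g_2+Q(g_1,g_1)=MA:\nabla_xu=w\cdot\nabla_xg_1$. Hence
\[
S_2=Q(g_1,g_2)+Q(g_2,g_1)+\eps Q(g_2,g_2)-\partial_tg-w\cdot\nabla_xg_2+\eps^{-1}R(f^0,F^0).
\]
The second bound in (\ref{src}) now follows from Lemma \ref{LQ} and (\ref{Rf0}).

The function $g_1$ is odd in $w$ and $g_2$ is even. Together with (\ref{af}) and (\ref{ex}), this shows that $\int S_2\,dw$ and $\int|w|^2S_2\,dw$ are $O(\eps)$. By (\ref{mu}),
\[
\int w\otimes w\,g_2\,dw=u\otimes u+pI-\mu\left(\nabla_xu+\nabla_xu^T\right).
\]
Therefore, by (\ref{af}), (\ref{ex}), and (\ref{VNS}),
\[
\int wS_2\,dw=-\partial_tu-u\cdot\nabla_xu-\nabla_xp+\mu\Delta_xu+\kappa\int(v-u)F^0dv+O(\eps)=O(\eps).
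\]
These estimates hold in $H^s(\T^3)$, which covers the case where $Z^\alpha$ contains only derivatives in $x$. If $Z^\alpha$ contains a factor $\eps\partial_{w_i}$, an integration by parts bounds the norm of $\mom(Z^\alpha S_2)$ by $C\eps\tn{S_2}_-$. This proves (\ref{src}).

\textbf{II. The energy estimate.} Suppose that $f\ge0$ and $\cE\le\Lambda^2$. The computation in this step is justified in step IV. By Sobolev embedding, $[g+h]\le C\Lambda$ for all $x$.

Apply $Z^\alpha$, $|\alpha|\le s$, to (\ref{eH}), take the inner product with $Z^\alpha H$, and integrate in $x$. The transport term contributes at most $C\tn H^2$. The term $\eta^{-1}D(Z^\alpha H,f)$ is estimated by (\ref{D2}). The other terms in $\eta^{-1}Z^\alpha D(H,f)$ are multiples of
\[
\frac\eps\eta\,D\left(Z^{\alpha-\alpha'}H,\ \eps^{-1}Z^{\alpha'}M+Z^{\alpha'}(g+h)\right),\qquad\alpha'\ne0.
\]
Here $H$ carries at most $s-1$ derivatives, so by (\ref{D1}) they contribute at most $C_\Lambda\tn H_\lambda^2$. For the remaining terms we use (\ref{D1}), Lemma \ref{LQ}, and (\ref{src}). Summing over $\alpha$, we get
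\begin{align*}
\frac d{dt}\tn H^2+c\tn H_\zeta^2\le{}&C_\Lambda\tn H_\lambda^2+C\left(\tn h+\Delta_0\right)\tn H_\lambda\\
&+C_\Lambda\eps\left(1+\tn H_+\right)\tn H_+.
\end{align*}
Since $\lambda=1+\eps\zeta$ and $\br v\le\zeta$, it follows for small $\eps$ that
\begin{equation}
\frac d{dt}\tn H^2\le C_\Lambda\left(\cE+\Delta_0^2\right).\label{EH}
\end{equation}

Next apply $Z^\alpha$ to (\ref{eh}). The terms containing $\cL$ or $Q$ give $\eps^{-2}\cL Z^\alpha h+\eps^{-1}B_\alpha$, where $B_\alpha$ is a sum of terms of the form $Q(h_1,h_2)+Q(h_2,h_1)$. Thus $\mom(B_\alpha)=0$. Each derivative falling on $M$ brings a factor $\eps$, so Lemma \ref{LQ} gives
\[
\int_{\T^3}\|B_\alpha\|_-^2dx\le C_\Lambda\tn h_+^2.
\]
Take the inner product with $Z^\alpha h=(Z^\alpha h)^\perp+\Pi Z^\alpha h$. We use (\ref{coer}) for the term with $\cL$, the bound (\ref{orth}) for $B_\alpha$ and $Z^\alpha S_2$, and Lemma \ref{LR} and (\ref{Rf0}) for the terms with $R$. The result is
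\begin{align*}
\frac d{dt}\tn h^2+\frac c{\eps^2}\cD\le{}&\frac{C_\Lambda}\eps\tn h_+\left(\cD^{1/2}+\eps^3\tn h\right)+C_\Lambda\tn h_+^2\\
&+C\tn H\,\tn h_++C\left(\cD^{1/2}+\eps\tn h\right).
\end{align*}
By (\ref{tail}), $\tn h_+\le C\tn h+\cD^{1/2}$. Hence, for small $\eps$, the right-hand side is at most $\frac c2\eps^{-2}\cD+C_\Lambda(\cE+\eps^2)$. Adding (\ref{EH}) and renaming the constants, we arrive at
\begin{equation}
\frac{d\cE}{dt}+\frac c{\eps^2}\cD\le C_\Lambda\left(\cE+\Delta_0^2\right).\label{EE}
\end{equation}

\textbf{III. Nonnegativity and uniqueness.} In this step the constants may depend on $\eps$, $\eta$, and the solutions considered. For $0\le\gamma\le1$, denote by $(\ref{BE})_\gamma$ the system obtained by adding $-\gamma\br v^2F$ and $-\gamma\br w^2f$ to the right-hand sides of (\ref{BE}). For any solution, Sobolev embedding shows that $\int|F|e^{|v|/2}dv$ and $\int|f|e^{|w|/2}dw$ are bounded in $(t,x)$. In particular the collision terms are integrable, and the equations can be integrated along characteristics.

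Let $F_-$ and $f_-$ be the negative parts, and put
\[
n_j(t)=\iint F_-\br v^jdv\,dx+\iint f_-\br w^jdw\,dx.
\]
We have $(Ff)_-\le F_-|f|+|F|f_-$, while $|z|$, $\br{v'}$, and $\br{w'}$ are at most $C\br v\br w$. Analogous bounds hold for collisions within one species. Each loss term is the unknown multiplied by a function of at most linear growth. Consequently, for every $r\ge1$,
\[
\frac{dn_1}{dt}\le Cn_2\le C\left(rn_1+e^{-r/4}\right).
\]
If $n_1(0)=0$, then $n_1(t)\le e^{Crt-r/4}$. Letting $r\to\infty$ shows that $n_1=0$ for $t<1/(4C)$, and then for all $t$ by iteration. Uniqueness follows from the same argument, with the negative parts replaced by the absolute values of the differences of two solutions.

\textbf{IV. Existence.} Fix $\eps$, $\eta$, and $\gamma>0$. Let $Y$ be the space of pairs $U=(F,f)$ on $[0,t_0]$, $t_0\le1$, that are continuous in time in the norm $\tn\cdot$ and square integrable in time in the norm $\tn\cdot_{\br\cdot^2}$. By the linear energy estimate, the damped transport equations with a source $S$ have a solution in $Y$, and
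\[
\|U\|_Y^2\le C_\gamma\left(\tn{U(0)}^2+\int_0^{t_0}\tn S_-^2dt\right).
\]
By Lemmas \ref{LQ}, \ref{LR}, and \ref{LD}, the collision terms define a bilinear map $B$ such that
\[
\tn{B(U,V)}_-\le C_{\eps,\eta}\left(\tn U\,\tn V_++\tn U_+\tn V\right).
\]
Since $\tn U_+^2\le\tn U\,\tn U_{\br\cdot^2}$, the right-hand side has norm at most $C_{\eps,\eta}t_0^{1/4}\|U\|_Y\|V\|_Y$ in $L^2(0,t_0)$. The contraction principle gives a solution of $(\ref{BE})_\gamma$, which continues as long as $\cE$ remains bounded. It is nonnegative by step III.

For this solution all terms in step II are integrable in time, and the energy identities follow by mollification in $x$. The damping adds $-\gamma\br v^2(H+F^0)$ to (\ref{eH}) and $-\gamma\br w^2(h+f^0/\eps)$ to (\ref{eh}). The leading terms have a favourable sign, and they absorb the commutators by Young's inequality. The remaining contribution is at most $C\gamma\cE+C_\eps\gamma$, since $\br wm\le C_\eps M^{-1/2}$. So (\ref{EE}) holds, with constants independent of $\gamma$, as soon as $C_\eps\gamma\le\eps^2$.

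By Gronwall's lemma and continuity, $\cE$ stays below $\Lambda^2$. Thus the solution exists on $[0,T']$ and satisfies (\ref{stab}). As $\gamma\to0$, these solutions are bounded in $H^s$ with exponential weights, and their time derivatives are bounded in $L^2$. A subsequence therefore converges in $C([0,T'];L^2)$, with every polynomial weight. The limit is a nonnegative solution of (\ref{BE}), and it satisfies (\ref{stab}) by weak lower semicontinuity.
\end{proof}

\section{The limit for general data\label{S6}}

It remains to prove Theorem \ref{T2}. With the uniform bounds at hand, we can follow the moment method of \cite{BGL,BDGR}.

\medskip
\begin{proof}
Apply Proposition \ref{P2} to the solution $(F^0,u,p)=(0,0,0)$ on $[0,1]$, with $2(\Lambda+2)$ in place of $\Lambda$. Since $\Delta_0\le2$, its hypothesis holds on an interval $[0,T]$ that depends only on $\Lambda$. This proves the first part of the theorem.

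Now consider a sequence as in the second part, and drop the index on $\eps$ and $\eta$. By (\ref{stab}), the functions $b_n=h_n^\perp/\eps$ satisfy
\begin{equation}
\sum_{|\alpha|\le s}\int_0^T\!\!\int_{\T^3}\|\partial_x^\alpha b_n\|_+^2\,dx\,dt\le C.\label{bn}
\end{equation}
Write $f_n=M+\eps h_n$ and $\Pi h_n=M\varphi_n$. The coefficients of $\varphi_n$, among them $u_n$, are bounded in $L^\infty(0,T;H^s)$. Passing to a subsequence, we have weak limits
\[
u_n\rightharpoonup u,\qquad h_n\rightharpoonup M\varphi,\qquad b_n\rightharpoonup b,\qquad\tfrac12M\varphi_n^2\rightharpoonup\Psi,\qquad u_n\otimes u_n\rightharpoonup\Sigma.
\]
Here $\varphi$ is a collision invariant. The weights $m_N$ increase to $M^{-1/2}$ as $N\to\infty$. Hence, by lower semicontinuity, $b\in L^2(\br wM^{-1}dw)$ for almost every $(t,x)$.

\textbf{I. The particles.} By (\ref{af}),
\begin{equation}
a_{f_n}=\kappa(u_n-v)+O\left(\eps\br v^2+\|h_n^\perp\|\right).\label{an}
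\end{equation}
Let $\phi(x,v)$ be smooth with compact support. Expanding $\phi(x,v')-\phi(x,v)$ to second order in the weak form of $D$ gives
\[
\frac1\eta\int D(F_n,f_n)\phi\,dv=\int F_n\left(\frac{a_{f_n}\cdot\nabla_v\phi}{1+\eta}+\kappa\frac\eta{\eps^2}\Delta_v\phi+O\left(\eps\br v^4\right)\right)dv.
\]
So the functions $t\mapsto\iint F_n\phi\,dv\,dx$ are uniformly Lipschitz. Since $\tn{F_n}\le C$, a subsequence of $F_n$ converges to some $F^0$ in $C([0,T];L^2)$, with every polynomial weight. By (\ref{bn}) and (\ref{an}), and since $\eps Q(F_n,F_n)\to0$, the limit satisfies the first equation in (\ref{VNS}). Moreover, by (\ref{ex}),
\begin{equation}
\frac1\eps\int wR(f_n,F_n)\,dw\rightharpoonup\kappa\int(v-u)F^0dv.\label{force}
\end{equation}

\textbf{II. The stress tensor.} The equation for the molecules can be written as
\[
\cL b_n+Q(h_n,h_n)=w\cdot\nabla_xh_n+\eps\,\partial_th_n-R(f_n,F_n).
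\]
The last two terms tend to zero as distributions, by the bound on $h_n$ and Lemma \ref{LR}. So does $Q(h_n,h_n)-Q(\Pi h_n,\Pi h_n)$, by Lemma \ref{LQ} and (\ref{bn}). Using (\ref{sq}), we obtain
\[
\cL(b-\Psi)=M\,w\cdot\nabla_x\varphi.
\]
Integration in $w$ gives $\mathrm{div}_xu=0$. Next we multiply by $\hat A/M$, and use the symmetry of $L$, the evenness of $\hat A$, and (\ref{mu}). Since $\frac12\int AM\varphi_n^2\,dw=u_n\otimes u_n-|u_n|^2I/3$, this gives
\begin{equation}
\int Ab\,dw=\Sigma-\tfrac13(\mathrm{tr}\,\Sigma)I-\mu\left(\nabla_xu+\nabla_xu^T\right).\label{stress}
\end{equation}

\textbf{III. The convection term.} Let $\varpi_n=\frac13\int|w|^2h_n\,dw$. The balance laws for momentum and energy are
\begin{align}
\partial_tu_n+\frac1\eps\nabla_x\varpi_n&=-\mathrm{div}_x\int Ab_n\,dw+\frac1\eps\int wR(f_n,F_n)\,dw,\label{mo}\\
\partial_t\varpi_n+\frac5{3\eps}\mathrm{div}_xu_n&=-\frac13\mathrm{div}_x\int w|w|^2b_n\,dw+\frac1{3\eps}\int|w|^2R(f_n,F_n)\,dw.\notag
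\end{align}
Both right-hand sides are bounded in $L^2((0,T)\times\T^3)$. Hence so is $\partial_t\mathbb Pu_n$, and $\mathbb Pu_n\to u$ in $C([0,T];L^2)$.

Write $u_n=\mathbb Pu_n+\nabla_xq_n$. Then $\nabla_xq_n\rightharpoonup0$, so $\Sigma-u\otimes u$ is the weak limit of $\nabla_xq_n\otimes\nabla_xq_n$. The balance laws imply that, in $L^2((0,T)\times\T^3)$,
\[
\eps\,\partial_t\nabla_xq_n+\nabla_x\varpi_n=O(\eps),\qquad\eps\,\partial_t\varpi_n+\tfrac53\Delta_xq_n=O(\eps).
\]
As in \cite{LM}, it follows that
\[
\mathrm{div}_x(\nabla_xq_n\otimes\nabla_xq_n)=\nabla_x\left(\tfrac12|\nabla_xq_n|^2-\tfrac3{10}\varpi_n^2\right)-\tfrac35\eps\,\partial_t(\varpi_n\nabla_xq_n)+O(\eps).
\]
Consequently, $\mathbb P\,\mathrm{div}_x\Sigma=\mathbb P\,\mathrm{div}_x(u\otimes u)$. We apply $\mathbb P$ to (\ref{mo}) and pass to the limit by means of (\ref{force}) and (\ref{stress}). This yields the second equation in (\ref{VNS}).
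\end{proof}

\end{document}
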